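# Global strong solutions for third grade fluids with the no-slip condition, and natural boundary regularity for the p-Stokes system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the third grade fluid equations with the no-slip condition have global $H^2$ solutions for arbitrary $H^2$ data in smooth bounded domains of dimension two or three. In dimension two the solution is unique, smooth data give smooth solutions, and well-posedness persists under multiplicative noise. The main step constructs an equivalent $H^2$ inner product in which the nonlinear viscosity is dissipative despite the pressure. The same construction gives the natural $W^{1,2}$ regularity up to the boundary for the $p$-Stokes system, for all $1<p<\infty$ and in every dimension.

## 1. Results

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded domain with $C^\infty$ boundary $\Gamma$. Put
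$$(\nabla u)_{ij}=\partial_ju_i,\qquad Au=\nabla u+\nabla u^\top,\qquad \mathcal V^k=\{u\in H^k\cap H^1_0:\operatorname{div}u=0\}.$$
When $u$ is fixed we write $A=Au$ and $L=\nabla u$. The third grade fluid equations with the no-slip condition are
$$\begin{gathered}\partial_t(u-\alpha\Delta u)+u\cdot\nabla u+\nabla\pi=\operatorname{div}(\nu A+N+\beta|A|^2A)+f,\\ N=\alpha(u\cdot\nabla A+L^\top A+AL)+\alpha_2A^2,\\ \operatorname{div}u=0,\qquad u|_\Gamma=0,\qquad u(0)=u_0.\end{gathered}\tag{1}$$
We assume only $\alpha,\beta>0$, $\nu\ge0$ and $\alpha_2\in\mathbb R$.

Busuioc and Iftimie obtained global $H^2$ solutions, unique for $d=2$, in the whole space and under Navier slip conditions [BI1, BI2]. Cipriano, Didier and Guerra [CDG] treated the two-dimensional stochastic problem with slip conditions.

With the no-slip condition, strong solutions were known only for short times or small data [AC, SV, BL, Be]. Global $H^1$ martingale solutions, without uniqueness, were obtained in [NCT] under the restriction $3\alpha^2+4(\alpha+\alpha_2)^2\le24\nu\beta$, following Paicu's method [Pa]. Global existence of strong solutions for large data is stated as open, even for $d=2$, in [TC, Remark 2.1].

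**Theorem 1.** *Let $d\in\{2,3\}$, $T<\infty$, $u_0\in\mathcal V^2$ and $f\in L^2(0,T;L^2)$.*

*(a) Problem (1) has a solution $u\in L^\infty(0,T;\mathcal V^2)\cap H^1(0,T;\mathcal V^1)$ with*
$$\sup_{t\le T}\|u\|_{H^2}^2+\int_0^T\big\||A|A\big\|_{H^1}^2dt\le Ce^{CT}\Big(\|u_0\|_{H^2}^2+\int_0^T\|f\|_2^2dt\Big),$$
*where $C$ depends only on $\Omega$ and the coefficients.*

*(b) If $d=2$, the solution is unique in this class. If also $u_0\in\mathcal V^k$ and $f\in L^2(0,T;H^{k-2})$ for an integer $k\ge3$, then $u\in L^\infty(0,T;\mathcal V^k)$. Smooth data give $u\in C^\infty([0,T]\times\overline\Omega)$.*

*(c) Let $d=2$. Replace $f\,dt$ by $f\,dt+\sum_i\sigma_i(u)\,dB_i$, with finitely many independent Brownian motions $B_i$ and Lipschitz maps $\sigma_i:\mathcal V^1\to L^2$. There is a unique adapted solution with continuous paths in $\mathcal V^1$ and $\mathbb E\sup_{t\le T}\|u\|_{H^2}^2<\infty$.*

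The second result concerns the $p$-Stokes system
$$-\operatorname{div}\big((\mu+|Au|)^{p-2}Au\big)+\nabla\pi=f,\qquad\operatorname{div}u=0,\qquad u|_\Gamma=0.\tag{2}$$
Its *natural regularity* is $V(Au)\in H^1(\Omega)$, where $V(P)=(\mu+|P|)^{(p-2)/2}P$. For the planar theory see [KMS].

For $d\ge3$ natural regularity is an open problem. Křepela and Růžička [KR] survey it and show that the relevant weight need not be a Muckenhoupt weight. The best previous results put the normal derivative of $V(Au)$ in $L^q$ with $q<2$. See [BKR] for $p>2$, and [BR] for $p<2$, where $q=(8p-4)/(3p)$ for $d=3$ and $\mu>0$.

**Theorem 2.** *Let $d\ge2$. The weak solution $u\in W_0^{1,p}$ of (2) satisfies $V(Au)\in H^1(\Omega)$ in each of these cases:*

1. *$1<p\le2$, $\mu\ge0$, $f\in L^{p'}$;*
2. *$p>2$, $\mu>0$, $f\in L^2$;*
3. *$p>2$, $\mu\ge0$, $f\in W^{1,p'}$.*

*In particular, $u\in H^2(\Omega)$ in case 2.*

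**Method.** We follow the mechanism of [CDG], which builds on [BI1, BI2]. The cubic stress dissipates an $H^2$ energy and absorbs the other nonlinear terms. A Galerkin basis orthogonal for both the $H^1$ and $H^2$ energies, an idea going back to [CO], preserves this estimate. Monotonicity and a Yudovich argument then give uniqueness.

Under slip conditions there is an explicit $H^2$ energy with this property. For the no-slip condition we construct one (Theorem 3). We estimate the pressure by splitting $A$ according to its dyadic *size*, in the spirit of Maz'ya's truncation method. This reduces the weighted estimates to unweighted linear ones. We do not claim uniqueness for (1) when $d=3$.

## 2. Linear preliminaries

We write $(\cdot,\cdot)$ for the $L^2(\Omega)$ product, $\|\cdot\|_q$ for the $L^q(\Omega)$ norm, and $\mathcal B(F)=\mathcal B(F,F)$ for a bilinear form. Matrix arguments of the forms below are symmetric. We use Korn's inequality and the pointwise bound $|\nabla^2v|\lesssim|\nabla Av|$ freely.

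Fix $\delta\in C^\infty(\overline\Omega)$, positive in $\Omega$ and equal to the distance to $\Gamma$ near $\Gamma$. Put $\mathbf n=\nabla\delta$. For $v\in\mathcal V^2$ we have $\nabla v=\partial_{\mathbf n}v\otimes\mathbf n$ and $\partial_{\mathbf n}v\cdot\mathbf n=0$ on $\Gamma$. Hence
$$\mathcal Zv:=\nabla v-(Av\,\mathbf n)\otimes\mathbf n=0\quad\text{on }\Gamma.\tag{3}$$

We need two classical facts about the Stokes system [Ga, Ch. IV; AG].

**(S1)** Let $\kappa\ge0$, $1<q<\infty$, $k\ge1$ and $\int h=0$. The problem
$$\kappa v-\operatorname{div}Av+\nabla\pi=g,\qquad\operatorname{div}v=h,\qquad v|_\Gamma=0,\qquad\textstyle\int\pi=0$$
is uniquely solvable, with $\|v\|_{W^{k,q}}+\|\pi\|_{W^{k-1,q}}\lesssim\|g\|_{W^{k-2,q}}+\|h\|_{W^{k-1,q}}$.

**(S2)** Let $\kappa=0$, $h=0$, $x\in\overline\Omega$ and $r\le\operatorname{diam}\Omega$. If $g=0$ in $\Omega\cap B(x,2r)$, then $v$ is smooth in $\overline\Omega\cap B(x,r)$, and there
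$$|\nabla^{j+1}v|\lesssim r^{-j-d/2}\|\nabla v\|_{L^2(\Omega\cap B(x,2r))}.$$
This is the rescaled local estimate, with the pressure removed by Nečas' inequality.

Let $Rg$ be the velocity in (S1) for $\kappa=0$, $h=0$. Approximating $g$ shows that $\mathcal V^\infty=\bigcap_k\mathcal V^k$ is dense in each $\mathcal V^k$. For a matrix field $F$ let $v_F=-R\operatorname{div}F$, with pressure $\pi_F$. For symmetric $F$ set
$$\Pi F=Av_F,\qquad\Sigma F=F-\Pi F+\pi_FI.$$
Then $\Pi$ is the $L^2$-orthogonal projection onto $A\mathcal V^1$, $\operatorname{tr}\Pi F=0$, and $\operatorname{div}\Sigma F=0$. Both operators are bounded on $L^q$, $1<q<\infty$, and on $H^1$.

**Lemma 1.** *For $F\in L^2$, $x\in\overline\Omega\setminus\operatorname{supp}F$ and $j=0,1,2$,*
$$|\nabla^{j+1}v_F(x)|\lesssim\int_\Omega|F(y)|\,|x-y|^{-d-j}dy.$$

*Proof.* By partitioning $F$, assume it is supported in $B(y,r)$ with $y\in\overline\Omega$ and $|x-y|=4r$. The map $F\mapsto\nabla v_F$ is an orthogonal projection on all $L^2$ matrix fields. For $H$ supported in $B(x,2r)$, (S2) at $y$ gives
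$$|(\nabla v_F,H)|=|(F,\nabla v_H)|\lesssim r^{-d/2}\|F\|_1\|H\|_2.$$
Now apply (S2) at $x$. ∎

For a Lipschitz function $\zeta$ on $\overline\Omega$, possibly vector valued, put
$$I_j\zeta(x)=\int_{\{y\in\Omega:\,|\zeta(y)-\zeta(x)|\ge1\}}|x-y|^{-d-j}dy.$$
The bound for $I_2$ below is Nguyen's inequality [Ng].

**Lemma 2.** $\ \|I_1\zeta\|_2^2+\|I_2\zeta\|_1+\|I_1\zeta\|_{L^1(\Gamma)}\lesssim\|\zeta\|_{H^1}^2$.

*Proof.* Extend $\zeta$ to $H^1(\mathbb R^d)$. Put $a=2d/(d+1)<2$ and $q=2d/(d-1)>2$. Let $M^a$ be the maximal function of $|\nabla\zeta|^a$, so that $\|M\|_2\lesssim\|\zeta\|_{H^1}$. The Sobolev–Poincaré inequality on the balls $B(x,2^{-i}r)$ bounds the mean of $|\zeta-\zeta(x)|^q$ over $B(x,r)$ by $C(rM(x))^q$. Thus, for $j=1,2$,
$$I_j\zeta(x)\lesssim\int_0^\infty\min\{1,(rM(x))^q\}\,r^{-j-1}dr\lesssim M(x)^j.$$

The boundary term is at most $\int_\Gamma\int_\Omega|\zeta(x)-\zeta(y)|^2|x-y|^{-d-1}$. It suffices to consider $y=y'+t\mathbf n(y')$ in a collar of $\Gamma$, where $|x-y|\gtrsim|x-y'|+t$. Inserting $\zeta(y')$ bounds this part by a constant times
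$$\int_\Gamma\int_\Gamma\frac{|\zeta(x)-\zeta(y')|^2}{|x-y'|^d}+\int_\Gamma\int_0^{t_0}\frac{|\zeta(y'+t\mathbf n)-\zeta(y')|^2}{t^2}.$$
The trace theorem and Hardy's inequality finish the proof. ∎

## 3. A tangential form

Let $X$ range over the vector fields $X_{jk}=\mathbf n_j\partial_k-\mathbf n_k\partial_j$. They are divergence free and satisfy $X\delta=0$. So the flow $\Phi_s$ of $X$ preserves volume, $\delta$, and the surface measure on $\Gamma_t=\{\delta=t\}$ for small $t$. Acting componentwise, put
$$\tau_sg=g\circ\Phi_s,\qquad D_s=\frac{\tau_s-1}s,\qquad\Box_s=\frac{2-\tau_s-\tau_{-s}}{s^2}.$$

Fix $\phi\in C_c^\infty(1,4)$ with $0\le\phi\le1$ and $\phi=1$ on $[2,3]$. For a large parameter $m$ define
$$\rho_s=\frac1m\phi\Big(\frac1m\log\frac\delta s\Big),\qquad\langle\!\langle g\rangle\!\rangle=\sum_X\int_0^\infty\!\!\int_\Omega g\,dx\,\frac{ds}s,$$
$$\mathcal T(F,G)=\langle\!\langle\rho_sD_sF:D_sG\rangle\!\rangle=\langle\!\langle\rho_s\Box_sF:G\rangle\!\rangle.$$
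The weight is supported where $e^{-4m}\delta\le s\le e^{-m}\delta$, and $\int\rho_s\,ds/s\le3$. We use differences with step comparable to $\delta$ because tangential derivatives would produce an uncontrolled vorticity term in Section 6.

**Until $m$ is fixed in Theorem 3, all constants are independent of large $m$.**

The functions $D_sg$ and $\Box_sg$ are averages of $\tau_tXg$ and $-\tau_tX^2g$ over $|t|\le s$. Since $\rho_s$ is invariant under the flow, Hölder's inequality gives
$$|\mathcal T(H,G)|\lesssim\|\nabla H\|_{q'}\|\nabla G\|_q,\qquad|\mathcal T(H,G)|\lesssim\sum_X\|X^2H\|_{q'}\|G\|_q.\tag{4}$$
We also use the boundary norm
$$[g]^2=\|g\|_{L^2(\Gamma)}^2+\sum_X\int_0^\infty\|D_hg\|_{L^2(\Gamma)}^2dh.$$
Multiplication by a smooth function is bounded in this norm.

**Lemma 3.** *Let $g\in H^1$ and $v\in\mathcal V^2$, and let $\sigma\in H^1$ be symmetric with $\operatorname{div}\sigma=0$. Then:*

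*(a) $[g]^2\lesssim\theta\|g\|_{H^1}^2+\theta^{-1}\big(\mathcal T(g)+\|g\|_2^2\big)$ for all small $\theta>0$. In particular $[g]\lesssim\|g\|_{H^1}$.*

*(b) $|(\nabla\sigma,\nabla Av)|\lesssim[\sigma]\,[Av]$.*

*(c) $|\mathcal T(\sigma,Av)|\lesssim\|\sigma\|_{H^1}\big(m^{-1}\|v\|_{H^2}+\|v\|_{H^1}\big)$.*

*Proof.* (a) On $\Gamma_t$ we have, for all real $\xi$,
$$\int_0^\infty\rho_s\frac{|e^{is\xi}-1|^2}{s^2}\frac{ds}s\gtrsim\min\{\xi^2,t^{-2}\}.$$
Indeed, let $s_1=e^{-2m}t$. If $|\xi|s_1\le1$, the interval $[e^{-3m}t,s_1]$ contributes $\gtrsim\xi^2$. Otherwise $[s_1/2,s_1]$ contributes $\gtrsim m^{-1}s_1^{-2}\ge t^{-2}$.

The spectral theorem for the unitary group $\tau_s$ on $L^2(\Gamma_t)$ now gives, for $h\ge t$,
$$\|D_hg\|_{L^2(\Gamma_t)}^2\lesssim e(t):=\int_0^\infty\!\!\int_{\Gamma_t}\rho_s|D_sg|^2\frac{ds}s.$$
For $h<1$ take $t=\theta h$ and integrate along normals:
$$\|D_hg\|_{L^2(\Gamma)}^2\lesssim e(\theta h)+h^{-2}\Big(\int_0^{\theta h}\|\nabla g\|_{L^2(\Gamma_r)}dr\Big)^2.$$
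By Hardy's inequality, the integral over $0<h<1$ is $\lesssim\theta^{-1}\mathcal T(g)+\theta\|\nabla g\|_2^2$. The rest of $[g]^2$ is $\lesssim\|g\|_{L^2(\Gamma)}^2\lesssim\|g\|_2\|g\|_{H^1}$.

(b) For smooth scalar functions $a,b$,
$$\Big|\int_\Omega(\partial_ka\,\partial_jb-\partial_ja\,\partial_kb)\Big|=\Big|\int_\Gamma(X_{jk}a)\,b\Big|\lesssim[a][b].$$
The inequality follows from the spectral theorem and $\int_0^\infty|e^{ih\xi}-1|^2h^{-2}dh=c|\xi|$. By (a), the bound for the left side extends to $a,b\in H^1$. Since $\operatorname{div}\sigma=0$,
$$(\nabla\sigma,\nabla Av)=2\sum_{i,j,k}\int\big(\partial_k\sigma_{ij}\,\partial_j\partial_kv_i-\partial_j\sigma_{ij}\,\partial_k\partial_kv_i\big).$$
Take $a=\sigma_{ij}$ and $b=\partial_kv_i$. Finally, $[\nabla v]\lesssim[Av]$ by (3).

(c) Since $|\nabla\Phi_s-I|\lesssim s$,
$$|\nabla D_sv-D_s\nabla v|\lesssim\tau_s|\nabla v|,\qquad|\operatorname{div}D_s\sigma|\lesssim\tau_s|\nabla\sigma|.$$
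Also $\delta|\nabla\rho_s|\lesssim\rho_s^\sharp:=m^{-2}|\phi'|(m^{-1}\log(\delta/s))$, and $\int\rho_s^\sharp\,ds/s\lesssim1/m$. Integrating by parts in $x$ gives
$$\begin{aligned}|\mathcal T(\sigma,Av)|&\lesssim\|\nabla\sigma\|_2\|\nabla v\|_2+\langle\!\langle\rho_s^\sharp|D_s\sigma|\,|D_sv|/\delta\rangle\!\rangle\\&\lesssim\|\nabla\sigma\|_2\Big(\|\nabla v\|_2+\frac1m\sum_X\|Xv/\delta\|_2\Big).\end{aligned}$$
As $Xv\in H_0^1$, Hardy's inequality applies. ∎

Say that a scalar Lipschitz function $\zeta$ *separates* $F$ and $G$ if it equals $1$ on the support of one and $0$ on the support of the other.

**Lemma 4.** *If $\zeta$ separates the Lipschitz fields $F$ and $G$, then*
$$|(\nabla\Pi F,\nabla G)|+|\mathcal T(\Pi F,G)|\lesssim\|F\|_\infty\|G\|_\infty\|\zeta\|_{H^1}^2.$$

*Proof.* Assume $|F|,|G|\le1$. The field $\Pi F$ is smooth near $\operatorname{supp}G$. Integration by parts and Lemma 1 give
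$$|(\nabla\Pi F,\nabla G)|\le\int_\Omega|\Delta\Pi F||G|+\int_\Gamma|\nabla\Pi F||G|\lesssim\|I_2\zeta\|_1+\|I_1\zeta\|_{L^1(\Gamma)},$$
and Lemma 2 applies.

For $\mathcal T$, fix $s$ and consider the cubes $Q$ of a grid of side $s$ that meet $\operatorname{supp}\rho_s$. Let $Q^*$ be the dilate of $Q$ by a fixed factor, so large that $|\Phi_tx-y|\ge|x-y|/2$ for $x\in Q$, $y\notin Q^*$ and $|t|\le s$. For large $m$ we have $Q^*\subset\Omega$, and $\delta$ varies by at most a factor $2$ on $Q^*$. In $\int_Q\rho_s\Box_s\Pi F:G$, split $F=F1_{\Omega\setminus Q^*}+F1_{Q^*}$.

By Lemma 1, $|\Box_s\Pi(F1_{\Omega\setminus Q^*})|\lesssim I_2\zeta$ on $Q\cap\operatorname{supp}G$. These terms contribute $\lesssim\langle\!\langle\rho_sI_2\zeta\rangle\!\rangle\lesssim\|\zeta\|_{H^1}^2$.

Let $\vartheta$ be the smaller of the volume fractions of $\{\zeta=0\}$ and $\{\zeta=1\}$ in $Q^*$, and let $q=2d/(d-1)$. The mean of $|\zeta-c|^q$ on $Q^*$ is at least $2^{-q}\vartheta$ for every constant $c$. So the Sobolev–Poincaré inequality gives $\vartheta^{2/q}\lesssim s^{2-d}\int_{Q^*}|\nabla\zeta|^2$.

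Now use the boundedness of $\Pi$ on $L^{q/2}$ or on its dual, measuring in $L^{q/2}$ the field supported in the smaller level set. This gives
$$\Big|\int_Q\rho_s\Box_s\Pi(F1_{Q^*}):G\Big|\lesssim\frac{s^{d-2}\vartheta^{2/q}}m\lesssim\frac1m\int_{Q^*}|\nabla\zeta|^2.$$
For each $s$ the cubes $Q^*$ have bounded overlap. A point $x$ lies in one of them only if $e^{-4m}\delta(x)/2\le s\le2e^{-m}\delta(x)$. This range has $ds/s$-measure $\lesssim m$, which cancels the factor $1/m$. ∎

## 4. An inner product in which the viscosity is dissipative

Let $0<\gamma\le1$. Let $\omega\in C^1(0,\infty)$ be positive and bounded near $0$, with
$$\gamma-1\le t\omega'(t)/\omega(t)\le1/\gamma.\tag{5}$$
Put $S(P)=\omega(|P|)P$ and $V(P)=\omega(|P|)^{1/2}P$. The standard equivalences [DE, Lemma 3], with constants depending only on $\gamma$, are
$$(S(P)-S(Q)):(P-Q)\simeq\omega(|P|+|Q|)|P-Q|^2\simeq|V(P)-V(Q)|^2.\tag{6}$$
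For a smooth field $A$, with $S=S(A)$, they give
$$\mathcal D:=\|V(A)\|_{H^1}^2\simeq\int\omega(|A|)(|A|^2+|\nabla A|^2)\simeq(S,A)_{H^1}.$$

**Lemma 5.** *Let $\mathcal Q$ be a nonnegative linear combination of $(\cdot,\cdot)$, $(\nabla\cdot,\nabla\cdot)$ and $\mathcal T$. Let $\mathcal B$ be a bilinear form on $H^1$ such that*

- *$|\mathcal B(F,G)|\le\mathcal Q(F)+\mathcal Q(G)$ for all $F,G$;*
- *$|\mathcal B(F,G)|\le K\|F\|_\infty\|G\|_\infty\|\zeta\|_{H^1}^2$ whenever $\zeta$ separates the Lipschitz fields $F,G$.*

*Then for every smooth $A$ and every $\varepsilon>0$,*
$$|\mathcal B(S,A)|\le\varepsilon(S,A)_{H^1}+C(\varepsilon,K,\gamma,d)\,\mathcal Q(S,A).$$

*Proof.* Choose a smooth $\psi\ge0$, supported in $[1/2,2]$, with $\sum_{k\in\mathbb Z}\psi(2^{-k}t)=1$ for $t>0$. Put
$$A_k=\psi(2^{-k}|A|)A,\qquad S_k=\psi(2^{-k}|A|)S,\qquad\omega_k=\omega(2^k).$$
Then $A=\sum A_k$ and $S=\sum S_k$ in $H^1$, by dominated convergence and because $\nabla A=0$ a.e. on $\{A=0\}$. Fix $\ell\ge3$.

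*Distant levels.* Let $\zeta_n=\min\{1,(2^{2-n}|A|-1)_+\}$. It equals $1$ where $|A|\ge2^{n-1}$ and $0$ where $|A|\le2^{n-2}$. By (5),
$$\sum_n\omega_n4^n\|\zeta_n\|_{H^1}^2\lesssim\mathcal D.\tag{7}$$
If $|j-k|>\ell$ and $n=\max(j,k)$, then $\zeta_n$ separates $S_j$ and $A_k$. Since $t^{1-\gamma}\omega(t)$ is nondecreasing,
$$\|S_j\|_\infty\|A_k\|_\infty\lesssim\omega_j2^{j+k}\le2^{-\gamma|j-k|}\omega_n4^n.$$
Hence $\sum_{|j-k|>\ell}|\mathcal B(S_j,A_k)|\lesssim K2^{-\gamma\ell}\mathcal D$. Choose $\ell$ so that this sum is at most $\varepsilon(S,A)_{H^1}$.

*Nearby levels.* For $|j-k|\le\ell$,
$$|\mathcal B(S_j,A_k)|=|\mathcal B(\omega_j^{-1/2}S_j,\omega_j^{1/2}A_k)|\le C_\ell\big(\omega_j^{-1}\mathcal Q(S_j)+\omega_k\mathcal Q(A_k)\big).$$
It remains to prove
$$\sum_k\big(\omega_k^{-1}\mathcal Q(S_k)+\omega_k\mathcal Q(A_k)\big)\lesssim\mathcal Q(S,A).\tag{8}$$
Regard $A_k$ and $S_k$ as functions of a matrix, and let $|P|\ge|Q|$. Then
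$$\omega_k^{-1}|S_k(P)-S_k(Q)|^2+\omega_k|A_k(P)-A_k(Q)|^2\lesssim\omega_k\min\{|P-Q|,2^k\}^2.$$
The left side vanishes except for the boundedly many $k$ with $2^k\simeq|P|$ or $2^k\simeq|Q|$. For these $k$ the right side is $\lesssim\omega(|P|)|P-Q|^2$. This is clear if $|Q|\ge|P|/2$. Otherwise use $\omega_k4^k\lesssim\omega(|P|)|P|^2$ and $|P|\le2|P-Q|$.

By (6), the sum over $k$ is therefore $\lesssim(S(P)-S(Q)):(P-Q)$. Taking $Q=0$ gives (8) for the $L^2$ product. Taking $P=A(\Phi_sx)$ and $Q=A(x)$ gives it for $\mathcal T$. Difference quotients give it for the gradient form. ∎

**Theorem 3.** *There are $m,K_1,K_2$, depending only on $\Omega$ and $\gamma$, such that the inner product*
$$\mathcal E(F,G)=(F,G)_{H^1}+K_1\mathcal T(F,G)+K_2(F,G)$$
*satisfies, for every $\omega$ as above and every $u\in\mathcal V^\infty$,*
$$\mathcal E\big(\Pi S(Au),Au\big)\ge\tfrac12\big(S(Au),Au\big)_{H^1}\gtrsim\|V(Au)\|_{H^1}^2.$$

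*Proof.* Consider the commutator forms
$$\begin{aligned}\mathcal C_0(F,G)&=(\nabla F,\nabla\Pi G)-(\nabla\Pi F,\nabla G)=(\nabla\Sigma F,\nabla\Pi G)-(\nabla\Pi F,\nabla\Sigma G),\\\mathcal C_1(F,G)&=\mathcal T(F,\Pi G)-\mathcal T(\Pi F,G)=\mathcal T(\Sigma F,\Pi G)-\mathcal T(\Pi F,\Sigma G).\end{aligned}$$
The second expressions hold because the range of $\Pi$ is trace free. By Lemma 4, both forms satisfy the separation hypothesis of Lemma 5, uniformly in $m$.

Put $\mathcal Q_m=m^{-1}(\cdot,\cdot)_{H^1}+m(\cdot,\cdot)$. Lemma 3(c) gives
$$|\mathcal T(\Sigma F,\Pi G)|+|\mathcal C_1(F,G)|\lesssim\mathcal Q_m(F)+\mathcal Q_m(G).\tag{9}$$
From $\mathcal T(\Pi G)=\mathcal T(G,\Pi G)-\mathcal T(\Sigma G,\Pi G)$ we get $\mathcal T(\Pi G)\lesssim(\mathcal T+\mathcal Q_m)(G)$.

By Lemma 3(a,b),
$$|\mathcal C_0(F,G)|\lesssim\|F\|_{H^1}[\Pi G]+[\Pi F]\|G\|_{H^1}.$$
Apply Young's inequality with a small parameter $\eta$, and then Lemma 3(a) with $\theta=\eta^2$. This shows that $\mathcal C_0$ satisfies the first hypothesis of Lemma 5 with
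$$\mathcal Q=C\eta(\cdot,\cdot)_{H^1}+C\eta^{-3}(\mathcal T+\mathcal Q_m).$$

Apply Lemma 5 with $\varepsilon=1/16$, and then choose $\eta$ small. We obtain $K_1$, independent of $m$, with
$$|\mathcal C_0(S,A)|\le\tfrac18(S,A)_{H^1}+K_1(\mathcal T+\mathcal Q_m)(S,A).$$
Next, (9) and Lemma 5 with $\varepsilon=1/(8K_1)$ give $K'$, independent of $m$, with
$$K_1|\mathcal C_1(S,A)|\le\tfrac18(S,A)_{H^1}+K'\mathcal Q_m(S,A).$$
Now fix a large $m\ge4(K_1+K')$ and put $K_2=m(K_1+K')$. Since $\Pi A=A$,
$$\mathcal E(\Pi S,A)=\mathcal E(S,A)-\mathcal C_0(S,A)-K_1\mathcal C_1(S,A)\ge\tfrac12(S,A)_{H^1}.\qquad∎$$

From now on $m$ is fixed, so $s\simeq\delta$ on the support of $\rho_s$. The form $\mathcal E$ is equivalent to the $H^1$ product. By (4) and integration by parts,
$$\begin{aligned}|\mathcal E(H,G)|&\lesssim\|H\|_{W^{1,q'}}\|G\|_{W^{1,q}},\\|\mathcal E(H,G)|&\lesssim\|H\|_{W^{2,q'}}\big(\|G\|_q+\|G\|_{L^q(\Gamma)}\big).\end{aligned}\tag{10}$$

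## 5. Proof of Theorem 2

For $0<\varepsilon<1$ put
$$\omega_\varepsilon(t)=\begin{cases}(\mu+\varepsilon+t)^{p-2}+\varepsilon,&p\le2,\\ \big(\mu+\varepsilon+\frac t{1+\varepsilon t}\big)^{p-2},&p>2.\end{cases}$$
Each $\omega_\varepsilon$ is bounded above and away from zero, and (5) holds with $\gamma=\gamma(p)$. So one form $\mathcal E$ serves for all $\varepsilon$. Let $S_\varepsilon,V_\varepsilon$ be the corresponding maps.

In cases 1 and 2 let $f_\varepsilon=f$. In case 3 choose smooth $f_\varepsilon\to f$ in $W^{1,p'}$, converging so slowly that $\varepsilon^{(p-2)/2}\|f_\varepsilon\|_{H^1}\le1$. Put $H_\varepsilon=ARf_\varepsilon$.

Take increasing finite-dimensional subspaces $E_n\subset\mathcal V^\infty$ with union dense in $\mathcal V^2$. Theorem 3 and Brouwer's theorem give $u_n\in E_n$ with
$$\mathcal E\big(\Pi S_\varepsilon(Au_n)-H_\varepsilon,Av\big)=0\qquad\text{for all }v\in E_n.$$
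Taking $v=u_n$ shows that $u_n$ is bounded in $H^2$ for fixed $\varepsilon$. Along a subsequence, $u_n\rightharpoonup u_\varepsilon$ in $H^2$. Write $A_\varepsilon=Au_\varepsilon$. Since $S_\varepsilon$ is Lipschitz, $S_\varepsilon(Au_n)\rightharpoonup S_\varepsilon(A_\varepsilon)$ in $H^1$.

The field $\Pi S_\varepsilon(A_\varepsilon)-H_\varepsilon$ lies in $A\mathcal V^2$ and is $\mathcal E$-orthogonal to that space, so it vanishes. Thus $u_\varepsilon$ solves the system with stress $S_\varepsilon$ and force $f_\varepsilon$. By lower semicontinuity,
$$\mathcal D_\varepsilon:=\|V_\varepsilon(A_\varepsilon)\|_{H^1}^2\lesssim\mathcal E(H_\varepsilon,A_\varepsilon),$$
uniformly in $\varepsilon$. We bound $\mathcal D_\varepsilon$ using (10) and (S1).

*Case 1.* Let $y=\|A_\varepsilon\|_{W^{1,p}}$. Then $\mathcal D_\varepsilon\lesssim\|f\|_{p'}\,y$. Hölder's inequality gives $y^2\lesssim\mathcal D_\varepsilon(1+\mu+y)^{2-p}$. Since $2-p<1$, both $y$ and $\mathcal D_\varepsilon$ are bounded.

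*Case 2.* Here $\mathcal D_\varepsilon\lesssim\|f\|_2\|A_\varepsilon\|_{H^1}\lesssim\|f\|_2\,\mu^{(2-p)/2}\mathcal D_\varepsilon^{1/2}$.

*Case 3.* Write $A_\varepsilon=A'+A''$, where $A'$ is the radial truncation of $A_\varepsilon$ at height $1/\varepsilon$. Then
$$|A'|\lesssim|V_\varepsilon(A_\varepsilon)|^{2/p},\qquad|A''|\lesssim\varepsilon^{(p-2)/2}|V_\varepsilon(A_\varepsilon)|.$$
Use the second bound in (10), with $q=p$ for $A'$ and $q=2$ for $A''$. The trace theorem gives $\mathcal D_\varepsilon\lesssim\|f_\varepsilon\|_{W^{1,p'}}\mathcal D_\varepsilon^{1/p}+\mathcal D_\varepsilon^{1/2}$.

In each case $V_\varepsilon(A_\varepsilon)$ is bounded in $H^1$, so a subsequence converges weakly in $H^1$ and almost everywhere. The maps $V_\varepsilon$ converge locally uniformly to the homeomorphism $V$, and $|P|^{\min(p,2)}\lesssim1+|V_\varepsilon(P)|^2$. Hence, along a subsequence, $u_\varepsilon\rightharpoonup u$ in $W_0^{1,\min(p,2)}$ and $A_\varepsilon\to Au$ a.e., with $V(Au)\in H^1$. Korn's inequality gives $u\in W_0^{1,p}$.

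Finally, $|S_\varepsilon(P)|^{\min(p',2)}\lesssim1+|V_\varepsilon(P)|^2$, so the stresses converge weakly to their pointwise limit. Therefore $u$ is the weak solution of (2), which is unique by monotonicity. ∎

## 6. The $H^2$ estimate for third grade fluids

Now let $d\le3$ and $\omega(t)=t^2$. For $u\in\mathcal V^\infty$ we then have
$$S=|A|^2A,\qquad V=|A|A,\qquad\mathcal D\simeq\int|A|^2(|A|^2+|\nabla A|^2).$$
The stress $N$ contains the full gradient $L$, which is not bounded pointwise by $A$. The next lemma compensates for this.

**Lemma 6.** *For $u\in\mathcal V^\infty$,*
$$\|\delta^{-1/2}\mathcal Zu\|_4^4+\|\delta^{-1/2}(u/\delta-L\mathbf n)\|_4^4+\big\||A|\,\mathcal Zu/\delta\big\|_2^2\lesssim\mathcal D.$$

*Proof.* For $\lambda>0$ let $\zeta=\frac2\lambda\big(1-\frac\lambda{4|A|}\big)_+A$. If $|A(x)-A(y)|>\lambda$, then $|\zeta(x)-\zeta(y)|\ge1$. By Lemma 2,
$$\iint_{|A(x)-A(y)|>\lambda}\frac{dx\,dy}{|x-y|^{d+2}}\lesssim\lambda^{-2}\int_{|A|>\lambda/4}(|A|^2+|\nabla A|^2).$$
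Integrating against $4\lambda^3d\lambda$ gives $\|A\|_{W^{1/2,4}}^4\lesssim\mathcal D$.

Consider the linear maps $G\mapsto\mathcal Zv_G$ and $G\mapsto v_G/\delta-(\nabla v_G)\mathbf n$. By (S1) and Hardy's inequality, they are bounded from $L^4$ to $L^4$ and from $W^{1,4}$ to $L^4(\delta^{-4}dx)$. For the second bound we use (3) and the identity $v(t)-tv'(t)=-\int_0^trv''(r)\,dr$ along normals. By real interpolation [Tr], they are bounded from $W^{1/2,4}$ to $L^4(\delta^{-2}dx)$. Since $v_A=u$, the first two estimates follow.

For the third, put $\mathcal RG=\mathcal Zv_G/\delta$. Hardy's inequality gives $\|\mathcal RG\|_2\lesssim\|G\|_{H^1}$. Moreover,
$$|\mathcal RG(x)|\lesssim\int|G(y)|\,|x-y|^{-d-1}dy\qquad(x\notin\operatorname{supp}G).$$
For the part of $G$ in $B(x,2\operatorname{dist}(x,\Gamma))$, this follows from Lemma 1 with $j=0$. For the rest, use (3) and integrate Lemma 1 with $j\le1$ along the segment from $x$ to a nearest boundary point.

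Let $A_{\le n-3}=\sum_{k\le n-3}A_k$, in the notation of Lemma 5. On $\{2^n\le|A|<2^{n+1}\}$ the last bound gives $|\mathcal RA_{\le n-3}|\lesssim2^nI_1\zeta_n$. Therefore
$$\big\||A|\mathcal RA\big\|_2^2\lesssim\sum_n16^n\|I_1\zeta_n\|_2^2+\sum_n4^n\|A-A_{\le n-3}\|_{H^1}^2.$$
The first sum is $\lesssim\mathcal D$ by Lemma 2 and (7). The second is $\lesssim\sum_n4^n\int_{|A|\ge2^{n-3}}(|A|^2+|\nabla A|^2)\lesssim\mathcal D$. ∎

**Lemma 7.** *For $u\in\mathcal V^\infty$, $\ |\mathcal E(\Pi N,A)|\lesssim\mathcal D^{1/2}\|u\|_{H^2}$.*

*Proof.* We have $\mathcal E(\Pi N,A)=\mathcal E(N,A)-\mathcal E(\Sigma N,A)$.

*Step 1: an auxiliary space.* Let $Z=H^1+\delta L^2$, with $\|F\|_Z=\inf\{\|F_1\|_{H^1}+\|F_2\|_2:F=F_1+\delta F_2\}$. Then
$$\mathcal T(F)^{1/2}+[F]\lesssim\|F\|_Z\qquad(F\in H^1).\tag{11}$$
The first bound holds because $s\simeq\delta$ on the support of $\rho_s$. The second holds because an element of $H^1\cap\delta L^2$ has zero trace.

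Write $L=L_0+\mathcal Zu$ with $L_0=(A\mathbf n)\otimes\mathbf n$. Then $\|L_0\otimes L_0\|_{H^1}^2\lesssim\mathcal D$ and
$$|L\otimes L-L_0\otimes L_0|\lesssim|A||\mathcal Zu|+|\mathcal Zu|^2.$$
Lemma 6 yields
$$\|L\otimes L\|_Z\lesssim\mathcal D^{1/2}.\tag{12}$$

*Step 2: the Stokes system preserves $Z$.* Given $(F,h)$, let $(z,\pi)$ solve (S1) with $\kappa=0$, force $-\operatorname{div}F$ and divergence $h-\bar h$, where $\bar h$ is the mean of $h$. We claim that $(F,h)\mapsto(\nabla z,\pi)$ is bounded on $Z$.

It is bounded on $H^1$, so consider $(F,h)=\delta(F',h')$ with $F',h'\in L^2$. Let $(z',\pi')\in H_0^1\times L^2$ correspond to $(F',h')$. Then $(z-\delta z',\pi-\delta\pi')$ solves a Stokes system with force
$$-(F'-Az'+\pi'I)\mathbf n+\operatorname{div}(z'\otimes\mathbf n+\mathbf n\otimes z')\in L^2$$
and divergence $\delta\bar h'-\bar h-\mathbf n\cdot z'\in H^1$. So this pair is bounded in $H^2\times H^1$. Since $\nabla(\delta z')=\delta\nabla z'+z'\otimes\mathbf n$, the claim follows.

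*Step 3: the term $\mathcal E(\Sigma N,A)$.* The field $b=u\cdot\nabla u$ vanishes on $\Gamma$ and satisfies $u\cdot\nabla A=Ab-L^2-(L^\top)^2$. Thus
$$N=\alpha Ab+F_0,\qquad\operatorname{div}b=\operatorname{tr}L^2,\tag{13}$$
where $F_0$ is a homogeneous quadratic expression in $L$.

The field $z=v_N-\alpha b$ solves the system of Step 2 with data $(F_0,-\alpha\operatorname{tr}L^2)$, and $\Sigma N=F_0-Az+\pi I$. By (12), $\|\Sigma N\|_Z\lesssim\mathcal D^{1/2}$. Lemma 3(b), (11) and $(\Sigma N,A)=0$ now give the required bound for $\mathcal E(\Sigma N,A)$.

*Step 4: the term $\mathcal E(N,A)$.* For symmetric $B$ we have $(L^\top B+BL):B=\operatorname{tr}(AB^2)$. Also
$$\big(\nabla(u\cdot\nabla A),\nabla A\big)=\tfrac12\sum_{k,l}\int A_{kl}\,\partial_kA:\partial_lA.$$
Using $|\nabla L|\lesssim|\nabla A|$, we obtain, as in [BI1],
$$|(N,A)_{H^1}|\lesssim\int|A|(|A|^2+|\nabla A|^2)\lesssim\mathcal D^{1/2}\|u\|_{H^2}.$$

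The term $\mathcal T(N-\alpha u\cdot\nabla A,A)$ is controlled by (11) and (12). For the remaining term,
$$|\mathcal T(u\cdot\nabla A,A)|=|\langle\!\langle\rho_s(u\cdot\nabla A):\Box_sA\rangle\!\rangle|\lesssim\sum_\pm\Big\langle\!\Big\langle\rho_s|\nabla A|\frac{|u|}\delta|D_{\pm s}A|\Big\rangle\!\Big\rangle.$$
By Lemma 6, $|u|/\delta\lesssim|A|+\delta^{1/2}r$ for a function $r$ with $\|r\|_4^4\lesssim\mathcal D$. By (6) and $s\simeq\delta$,
$$\frac{|u|}\delta|D_{\pm s}A|\lesssim|A||D_{\pm s}A|+s|D_{\pm s}A|^2+r^2\lesssim|D_{\pm s}V|+r^2.$$
Hence this term is $\lesssim\|\nabla A\|_2(\|\nabla V\|_2+\|r\|_4^2)\lesssim\mathcal D^{1/2}\|u\|_{H^2}$. ∎

Put $(u,v)_\alpha=(u,v)+\alpha(\nabla u,\nabla v)$, with norm $\|\cdot\|_\alpha$. Define $R_\alpha g\in\mathcal V^1$ by $(R_\alpha g,v)_\alpha=\langle g,v\rangle$ for $v\in\mathcal V^1$. Then (1) reads
$$\partial_tu=\mathcal F(u)+R_\alpha f,\qquad\mathcal F(u)=R_\alpha\big(-u\cdot\nabla u+\operatorname{div}(\nu A+N+\beta S)\big).$$
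Since $d\le3$, $\mathcal F$ is a continuous polynomial map $\mathcal V^{k+1}\to\mathcal V^k$ for every $k\ge1$.

**Proposition 8.** *There is an inner product $a_2$ on $\mathcal V^2$, equivalent to the $H^2$ product, such that*
$$a_2(\mathcal F(u),u)\le-c\,\mathcal D+C\|u\|_{H^2}^2\qquad(u\in\mathcal V^3).$$

*Proof.* By density we may take $u\in\mathcal V^\infty$. Let $v=\mathcal F(u)$. Then
$$\alpha Av=-\nu A-\Pi N-\beta\Pi S-AR(u\cdot\nabla u+v).$$
Write $v=v_1+v_2$ with $v_2=\beta R_\alpha\operatorname{div}S$. Test the equation for $v_1$ with $R_\alpha v_1\in\mathcal V^2$ and integrate the term $u\cdot\nabla A$ by parts. This gives $\|v_1\|_2\lesssim\|A\|_2+\|A\|_4^2$. By (S1),
$$\|AR(u\cdot\nabla u+v_1)\|_{H^1}\lesssim\|A\|_2+\mathcal D^{1/2},\qquad\|ARv_2\|_{W^{2,4/3}}\lesssim\|A\|_4^3.$$
The trace theorem applied to $V$ gives $\|A\|_4+\|A\|_{L^4(\Gamma)}\lesssim\mathcal D^{1/4}$. Theorem 3, Lemma 7 and (10) therefore yield
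$$\begin{aligned}\alpha\mathcal E(Av,A)&\le-2c\mathcal D+C\big(\mathcal D^{1/2}\|u\|_{H^2}+\|u\|_{H^2}^2+\|A\|_4^3\mathcal D^{1/4}\big)\\&\le-c\mathcal D+C\|u\|_{H^2}^2+C\|A\|_4^4.\end{aligned}$$
On the other hand,
$$(v,u)_\alpha=-\tfrac12\int\big(\nu|A|^2+(\alpha+\alpha_2)\operatorname{tr}A^3+\beta|A|^4\big)\le-\tfrac\beta4\|A\|_4^4+C\|A\|_2^2.$$
Take $a_2(u,v)=\alpha\mathcal E(Au,Av)+K_3(u,v)_\alpha$ with $K_3$ large. ∎

## 7. Proof of Theorem 1

For $k\ge3$ put $a_k(u,v)=\sum_{j\le k}(\nabla^ju,\nabla^jv)$. For each $k\ge2$, the compact embedding $\mathcal V^k\subset\mathcal V^1$ gives a basis $(e_i)$ with
$$a_k(e_i,v)=\lambda_i(e_i,v)_\alpha\quad(v\in\mathcal V^k),\qquad\lambda_i\uparrow\infty.$$
The projection $P_n$ onto the span of $e_1,\dots,e_n$ is orthogonal for both products. Since $a_2$ is nonlocal, the regularity of this basis needs a proof.

**Lemma 9.** *Each $e=e_i$ belongs to $\mathcal V^{k+1}$.*

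*Proof. Tangential derivatives.* We use Nirenberg's translation method. Let $Y$ be any smooth vector field tangent to $\Gamma$, with flow $\Psi_h$. The Piola transforms
$$U_hv=(\det\nabla\Psi_h)(\nabla\Psi_h)^{-1}\,v\circ\Psi_h$$
form a group on $\mathcal V^k$. We claim that, for $|h|\le1$,
$$|a_k(U_hv,U_hw)-a_k(v,w)|\lesssim|h|\,\|v\|_{H^k}\|w\|_{H^k}.\tag{14}$$
For the local terms this follows from the chain rule and a change of variables.

For the term $\mathcal T$, note that $\|AU_hv-(Av)\circ\Psi_h\|_{H^1}\lesssim|h|\|v\|_{H^2}$. By polarization and density, it suffices to show $|\frac d{dh}\mathcal T(F\circ\Psi_h)|\lesssim\|\nabla F\|_2^2$ for smooth $F$. With $\Phi_s^h=\Psi_h\Phi_s\Psi_{-h}$,
$$\mathcal T(F\circ\Psi_h)=\big\langle\!\big\langle(\rho_s\circ\Psi_{-h})\det\nabla\Psi_{-h}\;s^{-2}|F\circ\Phi_s^h-F|^2\big\rangle\!\big\rangle.$$
The weight has a bounded $h$-derivative because $|Y\delta|\lesssim\delta$. Also $|\partial_h\Phi_s^h|\lesssim s$ and $|F\circ\Phi_s^h-F|\lesssim s\int_0^1|\nabla F|\circ\Phi_{ts}^h\,dt$. The integrand is supported where $s\simeq\delta$, and all these maps change $\delta$ and volume by bounded factors. This proves (14).

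By (14) and the eigenvalue equation,
$$a_k(U_he-e,w)=\lambda_i(e,U_{-h}w-w)_\alpha+O(|h|)\|w\|_{H^k}=O(|h|)\|w\|_{H^k}.$$
Hence $\|e\circ\Psi_h-e\|_{H^k}=O(|h|)$, and so $Ye\in H^k$.

*Normal derivatives.* For solenoidal $\varphi\in C_c^\infty(\Omega)$, the eigenvalue equation gives $|\langle\Delta^ke,\varphi\rangle|\lesssim\|\varphi\|_{H^{k-1}}$. When $k=2$ we use here (4) and $X^2Ae\in L^2$. Taking $\varphi=\Delta\chi-\nabla\operatorname{div}\chi$ with $\chi\in C_c^\infty(\Omega)$ shows that $\Delta^{k+1}e\in H^{-k-1}$.

We now use the following fact. *If $j\in\mathbb Z$, $g\in H^j$, $Yg\in H^j$ for all tangent $Y$, and $\Delta g\in H^{j-1}$, then $g\in H^{j+1}$.* Indeed, the fields $\partial_a-\mathbf n_a\,\mathbf n\cdot\nabla$ and $(1-|\mathbf n|^2)\,\mathbf n\cdot\nabla$ are tangent to $\Gamma$. It follows that $\partial_a\partial_bg-\mathbf n_a\mathbf n_b\Delta g\in H^{j-1}$, so $\nabla^2g\in H^{j-1}$. Lions' lemma [AG] says that $\nabla g\in H^{l-1}$ implies $g\in H^l$ for every $l\in\mathbb Z$. Applying it twice proves the fact.

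Apply the fact to $g=\Delta^le$ with $j=k-2l$, successively for $l=k,k-1,\dots,0$. ∎

### Existence

Use the basis for $k=2$ and solve
$$\partial_tu_n=P_n\big(\mathcal F(u_n)+R_\alpha f\big),\qquad u_n(0)=P_nu_0.\tag{15}$$
Proposition 8 and Lemma 9 give
$$\frac d{dt}a_2(u_n)+2c\,\mathcal D(u_n)\le C\,a_2(u_n)+C\|f\|_2^2.$$
So $u_n$ exists on $[0,T]$ and satisfies the bound in (a). In addition, $\partial_tu_n$ is bounded in $L^2(0,T;\mathcal V^1)$.

By the Arzelà–Ascoli theorem, a subsequence converges to some $u$ in $C([0,T];W^{1,4})$. On bounded subsets of $\mathcal V^2$, convergence in $\mathcal V^1$ implies convergence in $W^{1,4}\subset L^\infty$, and hence weak convergence of $\mathcal F$ in $\mathcal V^1$. We may therefore pass to the limit in (15) tested with each $e_i$. The bound passes to the limit by lower semicontinuity. This proves (a).

### Uniqueness

From now on $d=2$. We use the Brezis–Gallouet inequality [BG],
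$$\|g\|_\infty\lesssim\|g\|_{H^1}\log^{1/2}\big(e+\|g\|_{H^2}/\|g\|_{H^1}\big).\tag{16}$$
Let $u,\tilde u\in\mathcal V^2$ have $H^2$ norms at most $K$, and put $w=u-\tilde u$. Since $S$ is monotone and $(\tilde u\cdot\nabla Aw,Aw)=0$,
$$(\mathcal F(u)-\mathcal F(\tilde u),w)_\alpha\le C_K\|w\|_\infty\|w\|_{H^1}+C\int(|\nabla u|+|\nabla\tilde u|)|\nabla w|^2.$$
For $q\ge2$, the Sobolev and Gagliardo–Nirenberg inequalities and (16) give
$$\|\nabla u\|_q+\|\nabla\tilde u\|_q\le C_K\sqrt q,\qquad\|\nabla w\|_{2q'}^2\le C_K\|w\|_\alpha^{2-2/q},\qquad\|w\|_\infty\le C_K\sqrt q\,\|w\|_\alpha^{1-2/q}.$$
Hence, with $C_K$ independent of $q$,
$$(\mathcal F(u)-\mathcal F(\tilde u),w)_\alpha\le C_K\sqrt q\,\|w\|_\alpha^{2-2/q}.\tag{17}$$
For two solutions with the same data this yields $\|w(t)\|_\alpha^2\le(C_Kt/\sqrt q)^q$. Letting $q\to\infty$ gives $w=0$.

### Higher regularity

Let $k\ge3$ and $u\in\mathcal V^{k+1}$. By (13), $z=\mathcal F(u)+u\cdot\nabla u$ solves
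$$z-\alpha\operatorname{div}Az+\nabla\pi=\operatorname{div}(\nu A+F_0+\beta S),\qquad\operatorname{div}z=\operatorname{tr}L^2,\qquad z|_\Gamma=0.$$
By (S1) and Moser's product estimates, $\|z\|_{H^k}\lesssim(1+\|\nabla u\|_\infty^2)\|u\|_{H^k}$. The usual commutator estimate gives $|a_k(u\cdot\nabla u,u)|\lesssim\|\nabla u\|_\infty a_k(u)$. Thus
$$a_k(\mathcal F(u),u)\lesssim(1+\|\nabla u\|_\infty^2)\,a_k(u).$$

Now let $u$ be the solution from (a), and suppose $u(t_0)\in\mathcal V^k$. Run (15) from time $t_0$ with the basis for $a_k$. Since $\|\nabla u_n\|_\infty^2\lesssim a_k(u_n)$, the approximations stay bounded in $H^k$ for a time depending only on $\|u(t_0)\|_{H^k}$ and $\|f\|_{L^2H^{k-2}}$. On that interval a subsequence converges in $C_tW^{1,\infty}$, and the limit is $u$ by uniqueness.

For $y=\log(e+a_k(u))$ we obtain
$$y(t)\le y(t_0)+C\int_{t_0}^t\big(1+\|\nabla u\|_\infty^2+\|f\|_{H^{k-2}}\big).$$
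By concatenation, this holds with $t_0=0$ as long as $u$ stays bounded in $H^k$. By (a) and (16), $\|\nabla u\|_\infty^2\le Cy$, with $C$ depending on $T$ and the data. Gronwall's lemma bounds $y$, so the argument continues up to $T$. For smooth data, smoothness in time follows by differentiating the equation. This proves (b).

### Noise

Add $\sum_iP_nR_\alpha\sigma_i(u_n)\,dB_i$ to (15), with the basis for $k=2$. We have $\|R_\alpha\sigma_i(u)\|_{H^2}\lesssim1+\|u\|_{H^1}$. Itô's formula for $a_2(u_n)$, Proposition 8, the Burkholder–Davis–Gundy inequality and Gronwall's lemma show that $u_n$ is global, with
$$\sup_n\mathbb E\sup_{t\le T}\|u_n\|_{H^2}^2<\infty.\tag{18}$$

Let $n<n'$, put $w=u_{n'}-u_n$, and take $K$ large. Let $\tau$ be the first time at which either $H^2$ norm exceeds $K$. By (18), $\mathbb P(\tau<T)\lesssim K^{-2}$. We have
$$(P_{n'}g'-P_ng,w)_\alpha=(g'-g,w)_\alpha+(g,(I-P_n)w)_\alpha,\qquad\|(I-P_n)v\|_\alpha\lesssim\lambda_n^{-1/2}\|v\|_{H^2}.$$
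Put $y(t)=\mathbb E\sup_{r\le t\wedge\tau}\|w(r)\|_\alpha^2$, and note that $y\le C_K$. Itô's formula, (17), and the Burkholder–Davis–Gundy and Jensen inequalities give
$$y(t)\le C_K\lambda_n^{-1/2}+C_K\sqrt q\int_0^ty^{1-1/q}.$$
Consequently
$$y(T)\le\Big((C_K\lambda_n^{-1/2})^{1/q}+C_KT/\sqrt q\Big)^q.$$
Let $n\to\infty$, then $q\to\infty$, then $K\to\infty$. This shows that $(u_n)$ is Cauchy in probability in $C([0,T];\mathcal V^1)$.

The limit is adapted, and it satisfies the bound (18) by Fatou's lemma. It solves the equation by the weak continuity of $\mathcal F$ used above and the Lipschitz continuity of the $\sigma_i$. The same estimate for two solutions, now without projection errors, gives pathwise uniqueness. This proves (c). ∎
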